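\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}

\def\Z{{\mathbf Z}}
\def\PP{{\mathbf P}}
\def\ua{{\underline a}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{Chain equivalence for symbols modulo three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove the analogue modulo $3$ of the chain equivalence theorem of Elman and Lam, for Milnor symbols of length two or three over every field, and for symbols of any length $n\geq 2$ over every field of characteristic $3$. The chains have bounded length, no roots of unity are assumed, and the ground field is not extended.\end{abstract}

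\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} Let $F$ be a field and $p$ a prime. An $n$-tuple $\ua=(a_1,\ldots,a_n)$ of elements of $F^\times$ determines a \emph{symbol} $\{\ua\}=\{a_1,\ldots,a_n\}$ in the Milnor $K$-group $K_n^M(F)/p$. The $a_i$ are called the \emph{slots}. Many tuples give the same symbol, and an equality $\{\ua\}=\{\ua'\}$ may a priori be explained only by a long computation with sums of symbols. The problem of \emph{chain equivalence} asks whether one can always get from $\ua$ to $\ua'$ by changing one slot at a time in an evident way, without ever leaving the set of symbols.

\subsection{Chain lemmas} For $a\in F^\times$, set $F_a=F$ if $a$ is a $p$-th power, and $F_a=F[t]/(t^p-a)$ otherwise. If $\gamma\in F^\times$ is a norm from $F_a$, then $\{a,\gamma\}=0$ by the projection formula. An \textbf{elementary move} on a tuple multiplies one slot $a_j$ by a nonzero norm from $F_{a_i}$, for some $i\neq j$. Such moves are reversible and preserve the symbol. Two tuples are \textbf{chain equivalent}, written $\ua\approx\ua'$, if a finite sequence of elementary moves joins them.

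For $p=2$, in characteristic not $2$, Elman and Lam \cite{elmanLam} proved that tuples with the same symbol are chain equivalent. (Their moves change two slots at once. The common slot lemma for quaternion algebras breaks these into elementary moves.) Their proof rests on Pfister forms, and much less is known for odd $p$.
\begin{enumerate}
\item Rost \cite{rostChain} proved chain equivalence for $p=3$ and $n=2$, when $F$ contains a primitive cube root of unity. This is the common slot lemma for cyclic algebras of degree $3$. See \cite{hkt,matzriVishne} for later treatments.
\item For general $p$ and $n$, Rost's Chain Lemma \cite{suslinJ,haesemeyerWeibel} is one of the steps in the proof of the Bloch--Kato conjecture. It implies that if $F_e$ splits a nonzero symbol, then $e$ can be made a slot. This conclusion is for fields of characteristic $0$ with no nontrivial extension of degree prime to $p$.
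\end{enumerate}
We know of no earlier case with $p$ odd and $n\geq 3$ in which chain equivalence is proved over general fields. Our main results give such cases for $p=3$.

\begin{theorem}\label{introThm1} Let $F$ be any field and let $n=2$ or $3$. Two $n$-tuples have the same symbol in $K_n^M(F)/3$ if and only if they are chain equivalent. The number of elementary moves needed is bounded by an absolute constant.\end{theorem}

\begin{theorem}\label{introThm2} Let $F$ be any field of characteristic $3$ and let $n\geq 2$. Two $n$-tuples have the same symbol in $K_n^M(F)/3$ if and only if they are chain equivalent. The number of elementary moves needed is bounded in terms of $n$ alone.\end{theorem}

We prove nothing for $p\geq5$, or for $n\geq4$ in characteristic different from $3$.

\subsection{Other results} Both theorems come from a more precise statement, Theorem \ref{thm:common}. It attaches explicit cubic forms to a tuple, and says that the forms attached to two presentations of a nonzero symbol have a value in common.

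An elementary move is described by an existential formula in the language of rings. The bound in Theorem \ref{introThm1} therefore has the following consequence.

\begin{corollary} There is a single existential formula in six free variables that expresses, over every field $F$, the equality $\{a,b,c\}=\{a',b',c'\}$ in $K_3^M(F)/3$.\end{corollary}

The paper is arranged as follows. Section \ref{sec:statement} introduces the cubic forms by way of an example and states Theorem \ref{thm:common}. Section \ref{sec:prelim} collects the background. In section \ref{sec:chains} we deduce Theorems \ref{introThm1} and \ref{introThm2} from Theorem \ref{thm:common}. The latter is proved in section \ref{sec:char3} in characteristic $3$, and in section \ref{sec:albert} in the other characteristics. These last two sections are independent of each other.

\subsection{A note on the proofs} In each case a symbol determines a quadratic space, and a presentation of the symbol determines a maximal totally isotropic subspace. Common values come from intersecting two such subspaces. For algebras of degree $3$, the relation between Kummer elements and isotropic subspaces is studied by Matzri and Vishne \cite{matzriVishne}. The passage from common values to chains is modeled on \cite{elmanLam}.

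In characteristic $3$ the quadratic space comes from the Cartier operator. In other characteristics, for $n=3$, it comes from an Albert algebra, and we must know that this algebra depends only on the symbol. This is a case of the question of Serre and Rost on the invariants of Albert algebras; see \cite{petersson}. Rost \cite{rostAlbert} proved it up to an extension of degree prime to $3$. We need it over $F$ itself, and relative to a cubic subfield, so we prove it in that form in Proposition \ref{prop:iso}. The descent argument there is patterned on Springer's proof of his odd degree theorem \cite{springer}.

\subsection{Notation} From now on $p=3$, and $k_n(F)=K_n^M(F)/3$. The empty symbol is the nonzero element $1\in k_0(F)$. \emph{We always assume that $n\geq2$, and that either $n\leq 3$ or $F$ has characteristic $3$.} The letter $\epsilon$ denotes a sign $\pm1$, and $\zeta$ a primitive cube root of unity. A subscript $E$ denotes extension of scalars to $E$. For forms $f$ and $g$, we write $f\perp g$ for $f(x)+g(y)$. A \emph{Lagrangian} in a nondegenerate quadratic space of dimension $2m$ is a totally isotropic subspace of dimension $m$.

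\section{Statement of the common value theorem}\label{sec:statement} This section defines the cubic forms attached to a tuple and states the theorem about them. We start with the example of symbol algebras.

\subsection{Symbol algebras of degree three}\label{subsec:example} Assume that $F$ has characteristic not $2$ or $3$ and contains $\zeta$, and that $\{a,b\}\neq0$. The symbol algebra $A=(a,b)_\zeta$ has generators $i,j$ with $i^3=a$, $j^3=b$ and $ji=\zeta ij$. Set $L=F(i)$. The elements of reduced trace zero form a nondegenerate quadratic space of dimension $8$ under $x\mapsto\Trd(x^2)$. The subspaces $Fi^{\epsilon}\oplus Lj$ are two Lagrangians with a hyperplane in common. On them the reduced norm is
\[\Nrd(ti^\epsilon+\ell j)=a^\epsilon t^3+bN_{L/F}(\ell).\]
If $\{a',b'\}=\{a,b\}$, then $(a',b')_\zeta\simeq A$, and we get a third Lagrangian $Fi'\oplus L'j'$. It meets one of the first two, by Lemma \ref{lem:lag} below. Since $A$ is a division algebra, the forms $a^\epsilon t^3\perp bN_{L/F}$ and $a't^3\perp b'N_{L'/F}$ have a common nonzero value for some $\epsilon$.

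\subsection{Norm forms and pure forms} The last conclusion makes sense without $\zeta$, and it has an analogue for longer symbols. Let $F$ again be arbitrary.

\begin{definition} Let $\ua$ be an $n$-tuple and $0\leq m<n$. The \textbf{norm form} $N_m$ is the following cubic form in $3^m$ variables. It depends only on $a_1,\ldots,a_m$.
\begin{itemize}
\item In characteristic $3$, $N_m(z)=\sum_{\mu\in\{0,1,2\}^m}a_1^{\mu_1}\cdots a_m^{\mu_m}z_\mu^3$.
\item In other characteristics, $N_0(t)=t^3$, the form $N_1$ is the norm of $L=F[t]/(t^3-a_1)$, and for $z_0,z_1,z_2\in L$,
\[N_2(z_0,z_1,z_2)=N_1(z_0)+a_2N_1(z_1)+a_2^{-1}N_1(z_2)-T_{L/F}(z_0z_1z_2).\]
\end{itemize}
For $0\leq r\leq n-2$, the \textbf{pure forms} of $\ua$ are
\[\psi_r^\epsilon(\ua)=a_{r+1}^\epsilon N_r\perp a_{r+2}N_{r+1}\perp\cdots\perp a_nN_{n-1}.\]
\end{definition}

\begin{theorem}\label{thm:common} Suppose $\{\ua\}=\{\ua'\}\neq0$ in $k_n(F)$. Let $0\leq r\leq n-2$, and suppose $a_i=a_i'$ for $i\leq r$. Then for some $\epsilon$ the forms $\psi_r^\epsilon(\ua)$ and $\psi_r^{+}(\ua')$ have a common nonzero value over $F$.\end{theorem}

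\section{Preliminaries}\label{sec:prelim} Everything in this section is known. Subsection \ref{subsec:albert} is used only in section \ref{sec:albert}.

\subsection{Quadratic and cubic forms} Call two Lagrangians \emph{adjacent} if their intersection has codimension one in each. Every nonzero Lagrangian is adjacent to another, as one sees from a hyperbolic basis.

\begin{lemma}\label{lem:lag} If $\Lambda^+$ and $\Lambda^-$ are adjacent, then every Lagrangian $\Lambda'$ has nonzero intersection with one of them.\end{lemma}
\begin{proof} By a dimension count, $\Lambda'$ contains a nonzero vector of $\Lambda^++\Lambda^-$. Modulo its radical $\Lambda^+\cap\Lambda^-$, this sum is a hyperbolic plane. So all its isotropic vectors lie in $\Lambda^+\cup\Lambda^-$.\end{proof}

\begin{lemma}\label{lem:quad} A cubic form $f$ that is isotropic over a quadratic extension $F(\theta)$ is isotropic over $F$.\end{lemma}
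\begin{proof} Let $x+\theta y$ be a nontrivial zero, with $x,y$ defined over $F$. We may assume $f(y)\neq0$. The cubic polynomial $f(x+ty)$ has a quadratic factor, hence a root $t_0\in F$. If $x+t_0y$ were zero, then $x+\theta y$ would be a nonzero multiple of $y$, contrary to $f(y)\neq0$.\end{proof}

\subsection{Symbols and norm forms} We use \cite{gilleSzamuely} as a reference for Milnor $K$-theory. By the transfer, $k_n(F)\to k_n(E)$ is injective when $[E:F]$ is finite and prime to $3$.

In characteristic $3$, the map sending $\{a_1,\ldots,a_m\}$ to $\dlog a_1\wedge\cdots\wedge\dlog a_m$ embeds $k_m(F)$ in $\Omega^m_F$, by the theorem of Bloch--Kato and Gabber \cite[Theorem 2.1]{blochKato}. So a symbol is nonzero exactly when its slots are $3$-independent. The set of values of $N_m$ is the field $F^3(a_1,\ldots,a_m)$.

In characteristic not $3$, suppose $\zeta\in F$ and $A=(a_1,a_2)_\zeta$. If $\sigma$ is conjugation by $j$ on $L=F[i]$, then
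\[\Nrd(x_0+x_1j+x_2j^{-1})=N_2(x_0,\sigma x_1,\sigma^2x_2).\]
Thus $N_2$ is the reduced norm of $A$. The algebra $A$ is split if and only if $\{a_1,a_2\}=0$, if and only if $a_2$ is a norm from $L$. Merkurjev and Suslin \cite[\S12]{merkurjevSuslin} proved that
\begin{equation}\label{eq:MS} \{a_1,a_2,\gamma\}=0\quad\text{implies}\quad\gamma\in\Nrd(A^\times).\end{equation}

\begin{lemma}\label{lem:last} Let $F$ be arbitrary, and suppose $0\leq m<n$ and $\{a_1,\ldots,a_m\}\neq0$. Then $N_m$ is anisotropic. If $\{a_1,\ldots,a_m,\gamma\}=0$, then $\gamma$ is a value of $N_m$.\end{lemma}
\begin{proof} The case $m=0$ is clear. If $F$ has characteristic $3$, or contains $\zeta$, the lemma restates the facts above. In the remaining case the symbol stays nonzero over $F(\zeta)$. So over that field $N_m$ is anisotropic and $N_m\perp-\gamma t^3$ is isotropic. The same then holds over $F$, by Lemma \ref{lem:quad}, and so $N_m$ represents $\gamma$.\end{proof}

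\subsection{Albert algebras}\label{subsec:albert} In this subsection $F$ has characteristic not $2$ or $3$ and contains $\zeta$. See \cite[\S\S38--40]{kmrt} or \cite{petersson} for background.

An Albert algebra $J$ has a unit $1$, a cubic norm $N$, a quadratic adjoint $x\mapsto x^\#$ with polarization $x\times y$, and a nondegenerate trace form $T(x,y)$. Write $T(x)=T(x,1)$. One has $x^{\#\#}=N(x)x$ and
\begin{align}
N(x+y)&=N(x)+T(x^\#,y)+T(x,y^\#)+N(y),\label{eq:sum}\\
x\times x^\#&=\left(T(x)T(x^\#)-N(x)\right)1-T(x^\#)x-T(x)x^\#.\label{eq:cross}
\end{align}
An injective linear map that preserves the unit and the adjoint is a homomorphism, as is a linear bijection that preserves the unit and the norm. The algebra is a \emph{division algebra} if $N$ is anisotropic.

\subsubsection{The first Tits construction} For $A=(a,b)_\zeta$ and $c\in F^\times$, the Albert algebra $J(a,b,c)$ is $A\oplus A\oplus A$, with unit $(1,0,0)$ and
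\begin{align*} N(x)&=\Nrd(x_0)+c\Nrd(x_1)+c^{-1}\Nrd(x_2)-\Trd(x_0x_1x_2),\\
x^\#&=(x_0^\#-x_1x_2,\;c^{-1}x_2^\#-x_0x_1,\;cx_1^\#-x_2x_0),\\
T(x,y)&=\Trd(x_0y_0+x_1y_2+x_2y_1).\end{align*}
The first summand is the Jordan algebra $A^+$. We will use the following results.
\begin{enumerate}
\item[(A1)] The symbol $\{a,b,c\}\in k_3(F)$ depends only on the isomorphism class of $J(a,b,c)$ (Rost \cite{rostInv}).
\item[(A2)] The algebra $J(a,b,c)$ is a division algebra if $\{a,b,c\}\neq0$, and is split otherwise (\cite{rostInv}, \cite[\S\S39--40]{kmrt}).
\item[(A3)] An embedding of $A^+$ in an Albert algebra $J$ extends to an isomorphism $J(a,b,c)\to J$ for some $c$ (Tits; see \cite{mccrimmon} or \cite[\S39]{kmrt}).
\item[(A4)] If $J(a,b,c)$ is a division algebra and ceases to be one over a cubic field extension $M$, then $M$ embeds in $J(a,b,c)$. Indeed, Petersson and Racine show that $M$ embeds in an isotope \cite{prCubic}, and that the isotopes of a first Tits construction are all isomorphic \cite{prSpringer}.
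\end{enumerate}

\subsubsection{The Springer form} Let $L\subseteq J$ be a cubic subfield and $V=L^\perp$. The rule $\ell v:=-\ell\times v$ makes $V$ an $L$-vector space of dimension $8$. For $v\in V$ write
\[v^\#=-Q(v)+\beta(v),\qquad Q(v)\in L,\quad\beta(v)\in V.\]
Then $Q$ is a nondegenerate quadratic form over $L$. With $Q(v,w)$ and $\beta(v,w)$ denoting polarizations, one has
\begin{equation}\label{eq:springer}\begin{gathered}\beta(\ell v)=\ell^\#\beta(v),\qquad N(\ell v)=N(\ell)N(v),\\ Q(v,\beta(v))=N(v),\qquad T(v,w)=T_{L/F}(Q(v,w)).\end{gathered}\end{equation}
See \cite[\S38.A]{kmrt} or \cite{prSpringer}. Comparing components in $v^{\#\#}=N(v)v$ gives
\begin{equation}\label{eq:betabeta} Q(\beta(v))=Q(v)^\#,\qquad\beta(\beta(v))=N(v)v-Q(v)\beta(v).\end{equation}

Suppose $L/F$ is cyclic and $J_L$ is split. Then $Q$ is hyperbolic. Indeed, $L\otimes_FL$ is spanned by three orthogonal primitive idempotents of $J_L$, and $V\otimes_FL$ is the sum of the three off-diagonal Peirce spaces. One of these is $(V,Q)$, and each is similar to the norm form of the split octonions.

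\section{From common values to chains}\label{sec:chains} Here we show that every nonzero value of a pure form can be made into a slot, and then deduce the theorems of the introduction from Theorem \ref{thm:common}. The field $F$ is arbitrary. Every chain constructed in this section has length bounded in terms of $n$.

\subsection{Multiplying a slot by a norm} We first record three changes that can be made in any two slots.

\begin{lemma}\label{lem:two} One has $(x,y)\approx(y,x^{-1})\approx(x^{-1},y^{-1})$. If $x^\epsilon+y\neq0$, then $(x,y)\approx(xy^{-\epsilon},x^\epsilon+y)$.\end{lemma}
\begin{proof} For $u\in F^\times$, the elements $u^{\pm1}$ and $1+u^{\pm1}$ are norms from $F_u$. Hence
\[(x,y)\approx(xy,y)\approx(xy,x^{-1})\approx(y,x^{-1}),\]
and doing this twice gives $(x^{-1},y^{-1})$. With $u=xy^{-\epsilon}$, we have $(x,y)\approx(u,y)\approx(u,y(1+u^\epsilon))$, and $y(1+u^\epsilon)=x^\epsilon+y$.\end{proof}

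\begin{lemma}\label{lem:binomial} Suppose $2\leq m<n$ and $\{a_1,\ldots,a_m\}\neq0$. Every nonzero value of $N_m$ is a quotient of two nonzero values of $N_{m-1}\perp a_mN_{m-1}$.\end{lemma}
\begin{proof} In characteristic $3$, set $K=F^3(a_1,\ldots,a_{m-1})$. The values of $N_{m-1}\perp a_mN_{m-1}$ form the plane $P=K+Ka_m$ in the cubic extension $K(a_m)$. For a nonzero $\nu\in K(a_m)$ we have $\nu P\cap P\neq0$, as required.

In other characteristics $m=2$. Write $b=a_2$ and $D(y_1,y_2)=bN_1(y_1)-b^{-1}N_1(y_2)$. Then $b^2D(y_1,y_2)=N_1(by_1)+bN_1(-y_2)$, so it suffices to express $N_2(z)$ as a quotient of nonzero values of $D$. The case $z_1=z_2=0$ can be set aside, since then $N_2(z)=N_1(z_0)/N_1(1)$. Otherwise $D(z_1,z_2)=N_2(0,z_1,-z_2)$ is nonzero by Lemma \ref{lem:last}.

Let $\#$ be the adjoint of the cubic algebra $L$, so that $yy^\#=N_1(y)$. Put $n_i=N_1(z_i)$, $\tau=T_{L/F}(z_0z_1z_2)$ and $\rho=T_{L/F}((z_0z_1z_2)^\#)$. Expanding the norm of a difference gives
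\begin{align*} b^{-1}N_1(bz_1^\#-z_0z_2)&=b^2n_1^2-bn_1\tau+\rho-b^{-1}n_0n_2,\\
bN_1(b^{-1}z_2^\#-z_0z_1)&=b^{-2}n_2^2-b^{-1}n_2\tau+\rho-bn_0n_1.\end{align*}
Subtracting, we obtain
\[D(z_0z_1-b^{-1}z_2^\#,\;z_0z_2-bz_1^\#)=D(z_1,z_2)N_2(z),\]
which proves the lemma.\end{proof}

\begin{lemma}\label{lem:round} Suppose $0\leq m<j\leq n$ and $\{a_1,\ldots,a_m\}\neq0$. Multiplying or dividing $a_j$ by a nonzero value $\nu$ of $N_m$ gives a tuple chain equivalent to $\ua$.\end{lemma}
\begin{proof} Since chains are reversible, it is enough to treat multiplication. If $m=0$, then $\nu$ is a cube, hence a norm from $F_{a_i}$ for every $i$. If $m=1$, this is again an elementary move.

For $m\geq2$ we use induction. By Lemma \ref{lem:binomial} we may assume $\nu=x+a_my$, where $x$ and $y$ are values of $N_{m-1}$. If $x$ or $y$ is zero, the claim follows from the inductive hypothesis and the fact that $a_m$ is a norm from $F_{a_m}$. Otherwise, use the inductive hypothesis to replace $a_m$ by $u=a_my/x$. Multiply $a_j$ by $1+u$, which is an elementary move. Then use the inductive hypothesis to restore $a_m$ and to multiply the $j$-th slot by $x$. As $x(1+u)=\nu$, we are done.\end{proof}

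\subsection{Values of pure forms are slots} The next proposition plays the part of the pure subform theorem for Pfister forms.

\begin{proposition}\label{prop:slot} Suppose $\{\ua\}\neq0$ and $0\leq r\leq n-2$. Then $\psi_r^\epsilon(\ua)$ is anisotropic. If $e$ is a nonzero value of it, then $\ua$ is chain equivalent to a tuple that begins $(a_1,\ldots,a_r,e,\ldots)$.\end{proposition}
\begin{proof} Let $z=(z_{r+1},\ldots,z_n)$ be a nonzero vector and $e$ the value of the form at $z$. Set $\epsilon_{r+1}=\epsilon$, and $\epsilon_i=1$ for $i>r+1$. Let $I$ be the set of $i$ with $z_i\neq0$. For $i\in I$, the value $\nu_i=N_{i-1}(z_i)$ is nonzero by Lemma \ref{lem:last}. Going through $I$ in decreasing order, use Lemma \ref{lem:round} to replace $a_i$ by $a_i\nu_i^{\epsilon_i}$. In terms of the new tuple,
\[e=\sum_{i\in I}a_i^{\epsilon_i}.\]

Let $j$ be the largest element of $I$. If $j=r+1$, then $e=a_{r+1}^\epsilon\neq0$, and we finish by inverting slots $r+1$ and $r+2$ if $\epsilon=-1$.

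If $j>r+1$, then $\epsilon_j=1$. For each other $i\in I$ in turn, apply the last part of Lemma \ref{lem:two} to slots $i$ and $j$. This adds $a_i^{\epsilon_i}$ to slot $j$. The sum is never zero, because $\{x,-x^{\pm1}\}=0$ while $\{\ua\}\neq0$. At the end slot $j$ holds $e$, which is therefore nonzero. The first part of Lemma \ref{lem:two} moves $e$ to position $r+1$.\end{proof}

\begin{proof}[Proof of Theorems \ref{introThm1} and \ref{introThm2}, assuming Theorem \ref{thm:common}] Suppose first that $\{\ua\}=0$. Let $m$ be maximal with $\{a_1,\ldots,a_m\}\neq0$. By Lemmas \ref{lem:last} and \ref{lem:round}, we may replace $a_{m+1}$ by $1$. Every element of $F^\times$ is a norm from $F_1=F$, so $\ua\approx(1,\ldots,1)$. This settles the case of the zero symbol.

Now suppose $\{\ua\}=\{\ua'\}\neq0$ and that the first $r$ slots agree, where $r\leq n-2$. By Theorem \ref{thm:common} and Proposition \ref{prop:slot}, we may replace $\ua$ and $\ua'$ by chain equivalent tuples whose first $r+1$ slots agree. Starting from $r=0$, we reach tuples that differ at most in the last slot. Then $\{a_1,\ldots,a_{n-1},a_n'/a_n\}=0$, and Lemmas \ref{lem:last} and \ref{lem:round} give $\ua\approx\ua'$.\end{proof}

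\section{Common values in characteristic three}\label{sec:char3} In this section $F$ has characteristic $3$ and $n\geq 2$ is arbitrary. We attach a quadratic space to a nonzero symbol and its first $r$ slots, and use it to prove Theorem \ref{thm:common}.

\subsection{The quadratic space of a symbol} Suppose $\{\ua\}\neq0$. Set
\[\omega=\dlog a_1\wedge\cdots\wedge\dlog a_n,\qquad K_m=F^3(a_1,\ldots,a_m).\]
Fix $r\leq n-2$. The monomials $a^\mu=a_{r+1}^{\mu_{r+1}}\cdots a_n^{\mu_n}$, with $\mu\in\{-1,0,1\}^{n-r}$, form a basis of $K_n$ over $K_r$. Let $V$ be the $K_r$-span of those with $\mu\neq0$. Let $\pi:K_n\to K_r$ be the projection with kernel $V$, and define a quadratic form on $V$ over $K_r$ by $q(x)=\pi(x^2)$.

\begin{lemma}\label{lem:intrinsic} The subset $V\subseteq F$ and the form $q$ depend only on $\omega$ and $K_r$.\end{lemma}
\begin{proof} First, $K_n=\{x\in F:dx\wedge\omega=0\}$, because $3$-independence of elements is equivalent to linear independence of their differentials. We claim that
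\[V=\{x\in K_n:\ xy\,\omega\text{ is exact for all }y\in K_r\}.\]
Let $M=a_1^{e_1}\cdots a_n^{e_n}$ be a monomial with some $e_i$ prime to $3$, and let $\omega_i$ be $\omega$ with the factor $\dlog a_i$ omitted. For $\lambda\in F$ we have $d(\lambda^3M\omega_i)=\pm e_i\lambda^3M\omega$. Hence $x\omega$ is exact for every $x\in V$. Since $K_rV=V$, this gives one inclusion.

Conversely, suppose $\pi(x)\neq0$, and take $y=\pi(x)^{-1}$. Then $xy\,\omega$ differs from $\omega$ by an exact form. But $\omega$ is not exact, since it is nonzero and fixed by the Cartier operator, which kills exact forms. This proves the claim. The decomposition $K_n=K_r\oplus V$ determines $\pi$, and hence $q$.\end{proof}

\subsection{The Lagrangians of a presentation} It remains to identify the sets of values of the pure forms inside $V$.

\begin{proof}[Proof of Theorem \ref{thm:common} in characteristic $3$] The element $\pi(a^\mu a^{\mu'})$ is $1$ if $\mu'=-\mu$, and is $0$ otherwise. So $q$ is nondegenerate, and a choice of one exponent from each pair $\pm\mu$ spans a Lagrangian. Choosing those $\mu$ whose last nonzero entry is $1$ gives
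\[\Lambda^+=a_{r+1}K_r+a_{r+2}K_{r+1}+\cdots+a_nK_{n-1}.\]
Replacing the single basis vector $a_{r+1}$ by $a_{r+1}^{-1}$ gives an adjacent Lagrangian $\Lambda^-$. Since $K_m$ is the set of values of $N_m$, the Lagrangian $\Lambda^\epsilon$ is exactly the set of values of $\psi_r^\epsilon(\ua)$.

The tuple $\ua'$ has the same $\omega$ and the same $K_r$. By Lemma \ref{lem:intrinsic}, the values of $\psi_r^+(\ua')$ form a Lagrangian in the same space $(V,q)$. The theorem now follows from Lemma \ref{lem:lag}.\end{proof}

\section{Common values in other characteristics}\label{sec:albert} We now prove Theorem \ref{thm:common} when the characteristic is not $3$. Until subsection \ref{subsec:end}, we assume in addition that the characteristic is not $2$ and that $\zeta\in F$. The role of Lemma \ref{lem:intrinsic} is taken by Proposition \ref{prop:iso}, which is proved in the first three subsections.

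\subsection{Matching pairs} Let $J=J(a,b,c)$ and $J'=J(a',b',c')$, where
\[u:=\{a,b,c\}=\{a',b',c'\}\neq0.\]
Let $L=F_\alpha$ be a cubic field, and suppose we are given embeddings of $L$ in both $J$ and $J'$. An \emph{$L$-isomorphism} is an isomorphism $J\to J'$ that is the identity on $L$.

\begin{proposition}\label{prop:iso} There exists an $L$-isomorphism $J\to J'$.\end{proposition}

Write $V,Q,\beta,N$ and $V',Q',\beta',N'$ for the objects of subsection \ref{subsec:albert} attached to $J$ and $J'$. By (A2), the forms $N$ and $N'$ are anisotropic. They become isotropic over $L$, so $J_L$ and $J'_L$ are split and $Q$, $Q'$ are hyperbolic. Fix adjacent Lagrangians $W^+,W^-\subseteq V$ and a Lagrangian $W'\subseteq V'$. An $L$-isomorphism restricts to an $L$-linear bijection $V\to V'$ that carries $Q$ to $Q'$ and $N$ to $N'$. Note that this whole setting is preserved by finite extensions of $F$ of degree prime to $3$.

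\begin{definition} A \textbf{matching pair} is a nonzero element $(v,v')\in V\oplus V'$ with $Q(v)=Q'(v')$ and $N(v)=N'(v')$. It is \textbf{isotropic} if $Q(v)=0$.\end{definition}

By anisotropy, both members of a matching pair are nonzero, and so is their norm. We will show that a single matching pair yields an $L$-isomorphism. The computations with the subalgebra generated by $L$ and one vector are of a known kind; compare \cite{prSpringer}, \cite[Chapter 4]{springerVeldkamp} and \cite{ganSavin}.

\begin{lemma}\label{lem:isoPair} If there is an isotropic matching pair, then there is an $L$-isomorphism.\end{lemma}
\begin{proof} Let $(v,v')$ be the pair, and set $\lambda=N(v)$ and $w=\beta(v)=v^\#$. By (\ref{eq:springer}) and (\ref{eq:betabeta}),
\[Q(w)=0,\qquad Q(v,w)=\lambda,\qquad\beta(w)=\lambda v.\]
In particular $v$ and $w$ are independent over $L$. For $\ell\in L$, formula (\ref{eq:cross}) applied to $\ell v$ shows that $(\ell v)\times(\ell^\#w)$ lies in $F$. So $\beta(\ell v,\ell^\#w)=0$, and therefore $\beta(m\ell v,m\ell^\#w)=0$ for all $m\in L$. The map $(\ell,m)\mapsto(m\ell,m\ell^\#)$ is an endomorphism of a six-dimensional torus with finite kernel, so it is dominant. As $F$ is infinite, it follows that $\beta(xv,yw)=0$ for all $x,y\in L$. Hence
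\begin{equation}\label{eq:nine}(\ell+xv+yw)^\#=(\ell^\#-\lambda xy)+(\lambda y^\#-\ell x)v+(x^\#-\ell y)w.\end{equation}

This formula involves only $L$ and $\lambda$. It holds equally for $v'$ in $J'$. It also holds for the generator $j$ of $A=(\alpha,\lambda)_\zeta$ inside $J(\alpha,\lambda,1)$, since $j$ is isotropic of norm $\lambda$. In that case the nine-dimensional space in (\ref{eq:nine}) is $A^+$. Thus the embeddings of $L$ in $J$ and $J'$ extend to embeddings of $A^+$.

By (A3), these extend to isomorphisms $J(\alpha,\lambda,c_1)\simeq J$ and $J(\alpha,\lambda,c_2)\simeq J'$. By (A1), we have $\{\alpha,\lambda,c_1\}=u=\{\alpha,\lambda,c_2\}$. So $c_1=c_2\Nrd(g)$ for some $g\in A^\times$, by (\ref{eq:MS}). The map
\[J(\alpha,\lambda,c_1)\to J(\alpha,\lambda,c_2),\qquad(x_0,x_1,x_2)\mapsto(x_0,x_1g,g^{-1}x_2),\]
preserves the norm and is the identity on $A^+$. It gives the required $L$-isomorphism.\end{proof}

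\begin{lemma}\label{lem:anyPair} If there is a matching pair, then there is an $L$-isomorphism.\end{lemma}
\begin{proof} Let $(v,v')$ be the pair. Set $q=Q(v)$, $\nu=N(v)$, $\delta=N_{L/F}(q)$ and $w=\beta(v)$. By Lemma \ref{lem:isoPair} we may assume $q\neq0$. Let $K=F(s)$, where $s^2+\nu s+\delta=0$, and put
\[z=sv+qw\in V_K.\]
Using (\ref{eq:sum}), (\ref{eq:springer}) and (\ref{eq:betabeta}), we find
\begin{align*}Q(z)&=s^2q+sq\nu+q^2q^\#=q(s^2+\nu s+\delta)=0,\\
N(z)&=s^3\nu+6s^2\delta+3s\nu\delta+\delta(\nu^2-2\delta).\end{align*}
We check that $z\neq0$. Otherwise $w=\kappa v$ for some $\kappa\in L_K$, and then $(\kappa+v)^\#=\kappa^\#-q$ lies in $L_K$. Taking the adjoint again gives $N(\kappa+v)(\kappa+v)\in L_K$. So $N(\kappa+v)=0$, which is impossible because $J_K$ is a division algebra.

The same formulas hold for $z'=sv'+q\beta'(v')$. Thus $(z,z')$ is an isotropic matching pair over $K$, and Lemma \ref{lem:isoPair} gives an $L_K$-isomorphism $\phi:J_K\to J_K'$. By Lemma \ref{lem:lag}, the space $\phi(W_K^\epsilon)$ meets $W'_K$ for some $\epsilon$. So the cubic form $N|_{W^\epsilon}\perp-N'|_{W'}$ is isotropic over $K$, and by Lemma \ref{lem:quad} it is isotropic over $F$. A nontrivial zero of this form is an isotropic matching pair over $F$. Applying Lemma \ref{lem:isoPair} once more finishes the proof.\end{proof}

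\subsection{A matching pair of degree prime to three} Next we produce a matching pair over some extension, by an intersection count. The lemma below is a version relative to $L$ of Rost's result in \cite{rostAlbert}.

\begin{lemma}\label{lem:bezout} There is a matching pair over a finite extension of $F$ of degree prime to $3$.\end{lemma}
\begin{proof} The space $W^+$ has dimension $12$ over $F$. Choose an $F$-subspace $U\subseteq W^+$ of dimension $7$. Let $k$ be the function field of $\PP(U)$, and let $x\in U_k$ represent the generic point. Since $k/F$ is purely transcendental, $J_k$ and $J_k'$ are division algebras.

Set $\lambda=N(x)$. As $T(x)=T(x^\#)=0$, we have $N(x-t1)=\lambda-t^3$. Hence $\lambda$ is not a cube in $k$, and $J$ is not a division algebra over $M=k(\sqrt[3]{\lambda})$. By (A2), neither is $J'$. By (A4), the field $M$ embeds in $J'_k$. So there is $y\in J_k'$ with $N'(y)=N(x)$.

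Let $\Gamma\subseteq\PP(U\oplus J')$ be the closure of the image of the $k$-point $[x:y]$. It is an $F$-variety of dimension $6$, contained in the hypersurface $N=N'$. Projection from $\PP(J')$ maps it birationally to $\PP(U)$. We claim that
\[\deg\Gamma\equiv1\pmod 3.\]
Let $\widetilde\Gamma$ be the blow-up of $\Gamma$ along the scheme $B=\Gamma\cap\PP(J')$, with exceptional divisor $D$. Let $H$ and $H_0$ be the pullbacks to $\widetilde\Gamma$ of the hyperplane classes of $\PP(U\oplus J')$ and $\PP(U)$. Then $H-H_0=D$, so $H^6-H_0^6$ is represented by a zero-cycle on $D$. Its degree is $\deg\Gamma-1$. On the other hand, $D$ maps to $B$, which lies in the hypersurface $N'=0$ of $\PP(J')$. Every closed point of that hypersurface splits $u$, and so has degree divisible by $3$. This proves the claim.

Now write the elements of $J'=L\oplus V'$ as $\ell+v'$. Over $F$, the condition $\ell=0$ consists of three linear equations, and the condition $Q'(v')=0$ consists of three quadratic equations. Their common zero locus in $\Gamma$ supports a zero-cycle of degree $8\deg\Gamma$, namely the localized top Chern class of $\mathcal O(1)^{\oplus3}\oplus\mathcal O(2)^{\oplus3}$ \cite[\S14.1]{fulton}. This degree is prime to $3$, so the locus has a closed point of degree prime to $3$. Homogeneous coordinates of that point form a matching pair over its residue field.\end{proof}

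\subsection{Descent} The graph of an $L$-isomorphism is a subspace of half the dimension of $V\oplus V'$, all of whose nonzero elements are matching pairs. This allows us to interpolate with polynomials of half the degree of the extension.

\begin{proof}[Proof of Proposition \ref{prop:iso}] By Lemmas \ref{lem:bezout} and \ref{lem:anyPair}, there is an $L_E$-isomorphism $\phi:J_E\to J_E'$ over an extension $E/F$ of some degree $m$ prime to $3$. We show that this implies the existence of an $L$-isomorphism over $F$. The proof is by induction on $m$, for all ground fields at once. We may assume $m>1$. If $E/F$ has a proper intermediate field, we apply the inductive hypothesis twice. So assume $E=F(\theta)$, and let $P\in F[t]$ be the minimal polynomial of $\theta$. Then $L_E=L[t]/(P)$.

Set $d=\lfloor m/2\rfloor$. The pairs $(v(t),v'(t))\in V[t]\oplus V'[t]$ of degree at most $d$ form an $L$-vector space of dimension $16(d+1)$. Impose the condition
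\[\phi(v(\theta))=v'(\theta),\]
which amounts to $8m$ linear equations over $L$. If $m$ is even, require also that the coefficient of $t^d$ lie in $W^+\oplus W'$, which amounts to $8$ more. In either case the solution space has dimension at least $8$. Choose a nonzero solution.

The polynomial $Q(v(t))-Q'(v'(t))\in L[t]$ is divisible by $P$. Its degree is less than $m$: for odd $m$ because $2d<m$, and for even $m$ because of the extra condition. Therefore
\begin{equation}\label{eq:interp}Q(v(t))=Q'(v'(t)),\qquad\text{and}\qquad P\text{ divides }G(t):=N(v(t))-N'(v'(t))\in F[t].\end{equation}
Divide the pair by the greatest common divisor of its coordinates in an $F$-basis of $V\oplus V'$. This divisor has degree less than $m$ and so is prime to $P$. Hence (\ref{eq:interp}) still holds, and now the pair vanishes at no point of the affine line. Let $e\leq d$ be its degree.

If the coefficient of $t^{3e}$ in $G$ is zero, then the leading coefficient of $(v(t),v'(t))$ is a matching pair over $F$, and Lemma \ref{lem:anyPair} finishes the proof. Otherwise $G/P$ has degree $3e-m$. This number is prime to $3$ and at most $m/2$. So $G/P$ has a root $\theta'$ for which $[F(\theta'):F]$ is prime to $3$ and at most $m/2$. Then $(v(\theta'),v'(\theta'))$ is a matching pair over $F(\theta')$. Lemma \ref{lem:anyPair} gives an $L$-isomorphism over that field, and the inductive hypothesis gives one over $F$.\end{proof}

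\subsection{The Lagrangians of a presentation}\label{subsec:end} We now drop the extra assumptions on $F$ and complete the proof.

\begin{proof}[Proof of Theorem \ref{thm:common} in characteristic not $3$] The pure forms are anisotropic by Proposition \ref{prop:slot}. So the assertion is that, for some $\epsilon$, the cubic form
\[\Psi^\epsilon=\psi_r^\epsilon(\ua)\perp-\psi_r^+(\ua')\]
is isotropic. Its coefficients are Laurent polynomials over $\Z$ in the slots.

We make two reductions. Suppose $F$ has characteristic $2$. Let $R$ be a complete discrete valuation ring with residue field $F$ and fraction field $K$ of characteristic $0$. Units of $R$ with residue $1$ are cubes, so lifting slots to $R^\times$ defines a homomorphism $k_n(F)\to k_n(K)$. It is injective, since a specialization map is a left inverse. Lift $\ua$ and $\ua'$, using the same lifts for the first $r$ slots. The hypotheses of the theorem then hold over $K$. A nontrivial zero of $\Psi^\epsilon$ over $K$, scaled to be primitive, reduces to one over $F$. So we may assume that the characteristic is not $2$. By Lemma \ref{lem:quad}, we may also assume $\zeta\in F$.

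The case $n=2$ was done in subsection \ref{subsec:example}. Let $n=3$, and write $\ua=(a,b,c)$ and $\ua'=(a',b',c')$. Let $J=J(a,b,c)$ and $J'=J(a',b',c')$, and let $i,j$ be the generators of $A=(a,b)_\zeta$.

Suppose $r=1$, so that $a=a'$. Take $L=F(i)$, with its evident embeddings in $J$ and $J'$. Using the product of $A$, set
\[W^\epsilon=\{(\ell j^\epsilon,x,0):\ell\in L,\ x\in A\}.\]
The formulas for the first Tits construction show that $W^\epsilon$ is a four-dimensional $L$-subspace of $V$. The first component of $(\ell j^\epsilon,x,0)^\#$ lies in $Lj^{-\epsilon}$, so $Q$ vanishes on $W^\epsilon$. Thus $W^+$ and $W^-$ are adjacent Lagrangians. The norm on $W^\epsilon$ is $b^\epsilon N_{L/F}(\ell)+c\Nrd(x)$, which is $\psi_1^\epsilon(\ua)$. Likewise $\psi_1^+(\ua')$ is the norm on a Lagrangian of $V'$. By Proposition \ref{prop:iso}, it is also the norm on a Lagrangian of $V$. Lemma \ref{lem:lag} now shows that some $\Psi^\epsilon$ is isotropic.

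Finally, suppose $r=0$. The cubic field $F_a$ lies in $J$ and splits $\{\ua'\}=\{\ua\}$. So it embeds in $J'$ by (A2) and (A4), and Proposition \ref{prop:iso} gives an isomorphism $J\simeq J'$. The elements of trace zero in $J$ form a nondegenerate quadratic space of dimension $26$ under $x\mapsto T(x,x)$. The $13$-dimensional subspaces
\[\Lambda^\epsilon=\{(ti^\epsilon+\ell j,x,0):t\in F,\ \ell\in F(i),\ x\in A\}\]
are adjacent Lagrangians. The norm on $\Lambda^\epsilon$ is $a^\epsilon t^3+bN_1(\ell)+c\Nrd(x)$, which is $\psi_0^\epsilon(\ua)$. The tuple $\ua'$ gives a third Lagrangian of the same space, on which the norm is $\psi_0^+(\ua')$. By Lemma \ref{lem:lag}, some $\Psi^\epsilon$ is isotropic. This proves Theorem \ref{thm:common}, and with it Theorem \ref{introThm1}.\end{proof}

\begin{thebibliography}{KMRT98}

\bibitem[BK86]{blochKato} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{63} (1986), 107--152.

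\bibitem[EL72]{elmanLam} R. Elman and T. Y. Lam, \emph{Pfister forms and $K$-theory of fields}, J. Algebra \textbf{23} (1972), 181--213.

\bibitem[Ful98]{fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GS14]{ganSavin} W. T. Gan and G. Savin, \emph{Twisted Bhargava cubes}, Algebra Number Theory \textbf{8} (2014), 1913--1957.

\bibitem[GS17]{gilleSzamuely} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, 2nd ed., Cambridge University Press, 2017.

\bibitem[HKT09]{hkt} D. Haile, J.-M. Kuo, and J.-P. Tignol, \emph{On chains in division algebras of degree $3$}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009), 849--852.

\bibitem[HW09]{haesemeyerWeibel} C. Haesemeyer and C. Weibel, \emph{Norm varieties and the chain lemma (after Markus Rost)}, Algebraic topology, Abel Symp., vol. 4, Springer, 2009, pp. 95--130.

\bibitem[KMRT98]{kmrt} M.-A. Knus, A. Merkurjev, M. Rost, and J.-P. Tignol, \emph{The book of involutions}, American Mathematical Society, 1998.

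\bibitem[McC70]{mccrimmon} K. McCrimmon, \emph{The Freudenthal--Springer--Tits constructions revisited}, Trans. Amer. Math. Soc. \textbf{148} (1970), 293--314.

\bibitem[MS82]{merkurjevSuslin} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1011--1046.

\bibitem[MV12]{matzriVishne} E. Matzri and U. Vishne, \emph{Isotropic subspaces in symmetric composition algebras and Kummer subspaces in central simple algebras of degree $3$}, Manuscripta Math. \textbf{137} (2012), 497--523.

\bibitem[Pet19]{petersson} H. P. Petersson, \emph{A survey on Albert algebras}, Transform. Groups \textbf{24} (2019), 219--278.

\bibitem[PR84a]{prCubic} H. P. Petersson and M. L. Racine, \emph{Cubic subfields of exceptional simple Jordan algebras}, Proc. Amer. Math. Soc. \textbf{91} (1984), 31--36.

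\bibitem[PR84b]{prSpringer} H. P. Petersson and M. L. Racine, \emph{Springer forms and the first Tits construction of exceptional Jordan division algebras}, Manuscripta Math. \textbf{45} (1984), 249--272.

\bibitem[Ros91]{rostInv} M. Rost, \emph{A (mod $3$) invariant for exceptional Jordan algebras}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{313} (1991), 823--827.

\bibitem[Ros99]{rostChain} M. Rost, \emph{The chain lemma for Kummer elements of degree $3$}, with an appendix by J.-P. Tignol, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{328} (1999), 185--190.

\bibitem[Ros02]{rostAlbert} M. Rost, \emph{On the classification of Albert algebras}, notes, 2002, available on the author's web page.

\bibitem[SJ06]{suslinJ} A. Suslin and S. Joukhovitski, \emph{Norm varieties}, J. Pure Appl. Algebra \textbf{206} (2006), 245--276.

\bibitem[Spr52]{springer} T. A. Springer, \emph{Sur les formes quadratiques d'indice z\'ero}, C. R. Acad. Sci. Paris \textbf{234} (1952), 1517--1519.

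\bibitem[SV00]{springerVeldkamp} T. A. Springer and F. D. Veldkamp, \emph{Octonions, Jordan algebras and exceptional groups}, Springer, 2000.

\end{thebibliography}
\end{document}
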